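# Deterministic Inference beyond Correlation Decay, with an Application to Polynomial-Time Counting in Ising Models

Claude

*Autonomous unpublished manuscript*

## Abstract

Partition functions and marginal probabilities are usually estimated by Markov chain simulation, and it is a basic question whether the randomness is needed. We focus on Ising models whose interaction matrix has all its eigenvalues in an interval of length less than one. Randomized polynomial-time approximation is known under this condition, and the constant one is optimal unless NP = RP. The standard deterministic methods do not apply, because the class contains models without spatial mixing and with complex zeros arbitrarily near the real parameters. We present a deterministic fully polynomial-time approximation scheme (FPTAS) throughout this regime on graphs of bounded degree. The couplings may have any signs, and the external fields are arbitrary. The algorithm runs a reversible pebble game on the history of a Markov chain, and stores functions by their coefficients in a basis of products of standardized residuals. We prove that polynomially many coefficients suffice whenever one quadratic inequality holds. The same theorem gives deterministic inference in sigmoid belief networks of any depth under an operator norm condition.

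## 1 Introduction

The Ising model is the basic model for interacting binary variables. Its partition function is #P-hard to compute exactly, so one asks for an estimate with relative error $\varepsilon$. An FPTAS is a deterministic algorithm that gives such an estimate in time polynomial in $1/\varepsilon$ and the number of spins.

For randomized algorithms there is a sharp criterion in terms of the interaction matrix $J$. Following Bauerschmidt and Bodineau (2019), Eldan et al. (2022) and Anari et al. (2022) showed that Glauber dynamics mixes rapidly if $\lambda_{\max}(J)-\lambda_{\min}(J)<1$, whatever the external fields. Galanis et al. (2024) showed that if $1$ is replaced by any larger constant, approximation is NP-hard, even for a suitable bounded degree. We ask whether randomness is needed on the tractable side of this threshold.

Deterministic counting on graphs of maximum degree $\Delta$ has been studied extensively. For example, Weitz (2006) uses correlation decay, Barvinok (2016) and Patel and Regts (2017) use the absence of complex zeros, and Feng et al. (2023) enumerate the random choices of a local sampler. Chen et al. (2024) give an FPTAS under coupling independence, which bounds the sum of the absolute influences of a spin.

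The spectral condition permits much stronger interactions than these methods tolerate. Consider complete trees of degree $\Delta\ge30$ with all couplings equal to $1/(5\sqrt{\Delta-1})$. Their spectral width is below $4/5$, but they lie beyond the uniqueness threshold. The leaves influence the root at every depth, the total influence is unbounded, and the Lee–Yang zeros accumulate at zero field (see Peters and Regts, 2020).

Several recent papers are closer to our problem. Yi (2026) gives an FPTAS under a one-sided spectral condition, for zero field and couplings of size $O(1/n)$. Yin and Zhang (2026) remove the degree bound for zero field, within the uniqueness regime. Bencs et al. (2026) and Chen et al. (2026) go beyond uniqueness for typical random instances. Montanari and Ren (2026) study the limiting free energy per site under a spectral condition, which determines the partition function up to a factor $e^{o(n)}$. To our knowledge, no FPTAS was available for all bounded-degree instances below the spectral threshold.

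Our main theorem, stated in Section 3.3, gives one. It follows from a general result on Bayesian networks of logarithmic depth. The hypothesis of that result compares two sums of squares, so it can exploit cancellation between couplings of different signs. In Section 4 we construct a sampler for the Ising model that satisfies the hypothesis. All proofs are in the appendices.

Several ingredients are borrowed. The orthonormal basis is the discrete martingale chaos (Privault, 2008), used for Bayesian networks by Heidari and Khardon (2025). Its description by controlled rotations is the quantum circuit of Low et al. (2014). The pebble game is due to Bennett (1989). Discarding small coefficients is familiar from classical simulation of quantum circuits (e.g., Aharonov et al., 2023). Our auxiliary spins discretize the Hubbard–Stratonovich transform in the manner of Simon and Griffiths (1973). Our contributions are the concentration bound that makes the truncation polynomial, and the construction and analysis of a sampler to which it applies.

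## 2 Estimands

### 2.1 Ising models

For a symmetric $n\times n$ matrix $J$ and a vector $h\in\mathbb R^n$, let
$$\mu(x)=Z^{-1}\exp\left(\tfrac12x^\top Jx+h^\top x\right),\qquad x\in\{-1,1\}^n.$$
The estimand is the normalizing constant $Z$.

### 2.2 Layered networks

A *network* has a node set $V=V_1\cup\dots\cup V_T$ divided into layers. We write $t(w)$ for the layer of $w$, and $V_{\le t}$, $V_{>t}$ for unions of layers. Each node $w$ has a set of parents in earlier layers and a variable $X_w\in\{-1,1\}$. Given the earlier layers, the variables in a layer are independent, with means
$$m_w=\tanh\theta_w,$$
where $\theta_w$ is a known real function of the parents. Parents and children are *neighbors*. Distance and connectivity refer to this undirected graph.

Let $\mathsf P$ be the joint law, and write $\|F\|$ for the $L_2(\mathsf P)$ norm of a function. For matrices, $\|\cdot\|$ is the operator norm. The estimand is $\mathsf P(X_o=1)$ for a given node $o\in V_T$.

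## 3 Estimators

### 3.1 The innovation basis

Define
$$s_w=\sqrt{1-m_w^2},\qquad \xi_w=\frac{X_w-m_w}{s_w},\qquad \xi_S=\prod_{w\in S}\xi_w.$$
The functions $\xi_S$, $S\subseteq V$, form an orthonormal basis of $L_2(\mathsf P)$. To check this, integrate out a latest node of $S\cup S'$ in $E[\xi_S\xi_{S'}]$, and repeat. Write $\widehat F(S)=E[F\xi_S]$. Let $N_w$ be the orthogonal projection onto the span of the $\xi_S$ with $w\in S$.

For each $t$, every $F$ has a unique expansion
$$F=\sum_{R\subseteq V_{>t}}F^t_R\,\xi_R,$$
where the $F^t_R$ are functions of the first $t$ layers. The vector $F^t=(F^t_R)_R$ satisfies $E|F^t|^2=\|F\|^2$. For $u\in V_{\le t}$, let $Q_u^t$ be the orthogonal projection that replaces each $F^t_R$ by
$$F^t_R-E\left[F^t_R\mid X_v:v\in V_{\le t}\setminus\{u\}\right].$$
Note that $Q_u^{t(u)}=N_u$, and that $Q_u^t=Q_u^T$ if $u$ has no child after layer $t$.

Suppose that $F$ vanishes unless the parents of $w$ take certain prescribed values. Let $m,s$ be the resulting values of $m_w,s_w$. Since $X_w=m_w+s_w\xi_w$ and $X_w\xi_w=s_w-m_w\xi_w$, multiplication by $X_w$ acts on each pair $(F_R^{t(w)-1},F_{R\cup\{w\}}^{t(w)-1})$, $w\notin R$, by the matrix
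$$\mathsf M=\begin{pmatrix}m&s\\ s&-m\end{pmatrix}.$$
Its entries are constants, so it acts in the same way on each pair $(\widehat F(S),\widehat F(S\cup\{w\}))$, $w\notin S$. Thus multiplication by $1\{X_w=\pm1\}$ is given by the complementary orthogonal projections $\Pi_\pm=(I\pm\mathsf M)/2$.

### 3.2 Truncated pebbling

We maintain a set $\Lambda$ of pebbled nodes. For each $a\in\{-1,1\}^\Lambda$, we store a vector $v_a$ that approximates the coefficients of $1\{X_\Lambda=a\}$. Let $\mathcal S_K$ be the family of sets $S$ such that $S\cup\{o\}$ lies in a connected set of at most $K$ nodes.

**Estimator definition:** Given $K$, the estimate $\widehat p_K$ is computed as follows.

1. Start with $\Lambda=\emptyset$ and the coefficient vector of the constant function $1$.
2. Call $\mathrm{Toggle}(o)$. The procedure $\mathrm{Toggle}(w)$ toggles each unpebbled parent of $w$, makes one *move* at $w$, and then toggles the same parents in reverse order. Its net effect on $\Lambda$ is to insert or delete $w$.
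3. During a move all parents of $w$ are pebbled, so $a$ determines $\Pi_\pm$. To insert $w$, set $v_{a,\pm}=\Pi_\pm v_a$. To delete $w$, set $v_a=\Pi_+v_{a,+}+\Pi_-v_{a,-}$.
4. After every move, set to zero all coordinates outside $\mathcal S_K$.
5. At the end $\Lambda=\{o\}$. Output $\widehat p_K=v_+(\emptyset)$.

Without step 4, the output would be exactly $\mathsf P(X_o=1)$.

### 3.3 Guarantees of accuracy in polynomial time

We count arithmetic operations on real numbers, including square roots, exponentials and logarithms. Every move is a linear map of norm at most one, so rounding errors accumulate only additively.

We use the following assumptions on the Ising model.

**A1.** Each row of $J$ has at most $\Delta$ nonzero entries off the diagonal.

**A2.** $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta$, where $0<\delta<1$.

**Theorem 1.** *Assume A1 and A2. There is a deterministic algorithm that, for every $h\in\mathbb R^n$ and $\varepsilon\in(0,1/2)$, returns $\widehat Z$ with*
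$$(1-\varepsilon)Z\le\widehat Z\le(1+\varepsilon)Z$$
*in time $(n/\varepsilon)^{C}$, where $C$ depends only on $\Delta$ and $\delta$.*

Theorem 1 is a worst-case statement, and both assumptions can be checked from the input. Unless P = NP, the constant $1$ in A2 cannot be replaced by a larger constant that works for every $\Delta$ (Galanis et al., 2024).

For networks we use two further assumptions.

**A3.** Every node has at most $d$ neighbors, where $d\ge2$, and neighbors are at most $L$ layers apart.

**A4.** There are constants $\beta>0$ and $C_0$ such that
$$\sum_{u\in V_{\le t}}\omega_u\|N_uF\|^2\le C_0\sum_{u\in V_{\le t}}\omega_u\|Q_u^tF\|^2$$
for all $t$, all $F$, and all positive weights satisfying $\omega_u\le e^\beta\omega_v$ whenever $u,v$ are neighbors.

**Theorem 2.** *Assume A3 and A4. There is a constant $C$ such that $K=\lceil C\{T+\log(1/\varepsilon)\}\rceil$ gives*
$$|\widehat p_K-\mathsf P(X_o=1)|\le\varepsilon.$$
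*The estimator uses $e^{O(T)}\varepsilon^{-O(1)}$ operations. All constants depend only on $d,L,\beta,C_0$.*

Assumption A4 says that the dependence of a function on the innovations is controlled by its dependence on the variables themselves. It does not require coupled copies of the network to coalesce, and it does not require reversibility. The next result includes, for example, parallel kinetic Ising models with asymmetric couplings.

**Corollary 1.** *There is an absolute constant $c>0$ with the following property. Assume A3 with $L=1$, and let $\theta_w=h_w+\sum_uA_{uw}X_u$. Suppose $\|A\|\le1-\delta$, and every row and column of $A$ has squared Euclidean norm at most $c\delta$. Then $\mathsf P(X_o=1)$ can be computed deterministically to within $\varepsilon$ in time $(|V|/\varepsilon)^{C(d,\delta)}$, whatever the depth.*

## 4 A sampling network for the Ising model

We were not able to verify A4 for ordinary Glauber dynamics. We instead move almost all of the interaction to weakly coupled auxiliary spins.

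### 4.1 Splitting the interaction

Put $\delta'=\delta/4$. Adding a multiple of the identity to $J$ does not change $\mu$, so we may assume that the spectrum of $J$ lies in $[\delta',1-\delta']$. Color the interaction graph properly with $k=\Delta+1$ colors.

**Lemma 1.** *For every $\eta>0$ one can compute in polynomial time a decomposition $J=BB^\top+J'$ such that $\|J'\|\le\eta$, and $J'_{uv}=0$ whenever $u,v$ have the same color. The number of nonzero entries in each row and column of $B$ and $J'$ is bounded in terms of $\Delta,\delta,\eta$.*

The range of $J'$ grows as $\eta$ decreases, but the number of colors does not. This is what will make $J'$ negligible.

Let $b_j$ be the columns of $B$. Let $I_j$ be their supports, and put $k'=\max_j|I_j|$. Fix large integers $M,H$, and define
$$\phi_j(x)=\frac{b_j^\top x}{\sqrt{MH}},\qquad W_j(x)=\tfrac12(b_j^\top x)^2-MH\log\cosh\phi_j(x),\qquad \gamma=H^{-1/(2k')}.$$
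Expand $e^{W_j(x)}=\sum_{S\subseteq I_j}c_{j,S}\prod_{u\in S}x_u$. For $z_j\in\{-1,1\}^{I_j}$, put
$$g_j(z_j)=\sum_{S\subseteq I_j}c_{j,S}\prod_{u\in S}\frac{z_{j,u}}{\tanh\gamma}.$$
Since $W_j=O(1/H)$, we have $g_j=1+O(H^{-1/2})$, which is positive for large $H$.

Introduce further spins $y_{j,i,l}\in\{-1,1\}$ for $i\le M$ and $l\le H$, and let
$$\pi(x,y,z)\propto\exp\Big(\tfrac12x^\top J'x+h^\top x+\sum_{j,i,l}y_{j,i,l}\,\phi_j(x)+\gamma\sum_j\sum_{u\in I_j}z_{j,u}x_u\Big)\prod_jg_j(z_j).$$
Up to constants, summing over $y$ gives $\prod_j\cosh^{MH}\phi_j(x)$, and summing over $z$ gives $\prod_je^{W_j(x)}$. Their product is $\exp(x^\top BB^\top x/2)$. Hence the $x$-marginal of $\pi$ is exactly $\mu$.

### 4.2 Update schedule

In the first layer, draw all spins independently and uniformly. Then run rounds indexed cyclically by $i=1,\dots,M$. Each round resamples spins from their conditional laws under $\pi$, in the following order.

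1. Resample the $x$ spins in $k$ layers, one color at a time.
2. Resample the batch $(y_{j,i,l})_{j,l}$ in one layer.
3. Resample the $z$ spins in $k'$ layers, with at most one spin of each $z_j$ per layer.

The spins in a layer are conditionally independent, and every layer after the first preserves $\pi$. Each resampled spin is a new node. Its parents are the most recent nodes of the spins with which it interacts. Thus A3 holds with constants depending only on $\Delta,\delta,\eta,M,H$.

**Proposition 1.** *There are $\eta,M,H,\beta,C_0$, depending only on $\Delta$ and $\delta$, for which this network satisfies A4. This remains true if the first layer has arbitrary means in $(-1,1)$.*

## 5 Recommendations and future directions

Our results show that randomness is not needed for polynomial-time approximation of bounded-degree Ising models below the spectral threshold. The exponent given by the proof is very large, and we do not recommend the algorithm as a practical substitute for simulation.

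To apply the method to another model, it suffices to construct a local binary sampler and verify A4 for all product initial laws. Rapid mixing then follows from Lemma 5 below. We do not know whether every spectrally independent system of bounded degree has such a sampler. Removing A1 also remains open, since our bound on $|\mathcal S_K|$ uses the degree.

## Appendix A. Locality of the projections

Let $\mathcal L_t=V_{t-L+1}\cup\dots\cup V_t$, where layers with nonpositive index are empty. Nodes of $V_{\le t}\setminus\mathcal L_t$ have no children after layer $t$.

**Lemma 2.** *Assume A3.*

*(i) $N_v$ commutes with $Q_u^t$ if $v\in V_{>t}$.*

*(ii) $Q_u^t$ commutes with $Q_v^s$ if $\mathrm{dist}(u,v)>2|t-s|+4$.*

*(iii) For $u\in\mathcal L_t$, we have $\|Q_u^tF\|^2\le\sum_v\|N_vF\|^2$, where the sum is over $v\in\mathcal L_t$ within distance $2L+2$ of $u$.*

*Proof.* In *frame $t$*, represent $F$ by the vector
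$$\big(\sqrt{\mathsf P(X_{V_{\le t}}=x)}\;F_R^t(x)\big)_{x,R}\in(\mathbb R^2)^{\otimes V}.$$
The factor of $v$ is indexed by $x_v$ if $t(v)\le t$, and by membership in $R$ otherwise. This representation is an isometry onto the tensor product.

In frame $t$, the operator $Q_u^t$ acts only on $u$ and its Markov blanket in $V_{\le t}$. These nodes are within distance $2$ of $u$. For $v\in V_{>t}$, the operator $N_v$ acts only on factor $v$. This proves (i).

One passes from frame $t-1$ to frame $t$ by applying, for each $w\in V_t$, an orthogonal matrix on factor $w$ that depends on the values of its parents. These operators commute. Changing the frame by one therefore enlarges the support of an operator by distance at most $2$. This proves (ii).

For (iii), work in frame $s=t(u)-1$. There $Q_u^t$ acts only on the set $U$ of nodes of $V_{\le t}$ within distance $2L+2$ of $u$. It annihilates every function of the first $s$ layers. Being the identity outside $U$, it also annihilates the range of $\Pi=\prod_{v\in U\cap V_{>s}}(I-N_v)$. Hence
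$$\|Q_u^tF\|^2\le\|(I-\Pi)F\|^2\le\sum_{v\in U\cap V_{>s}}\|N_vF\|^2.\qquad\square$$

## Appendix B. Proof of Theorem 2

The connected component of $o$ is independent of the other nodes and inherits A4. We may therefore assume that the network is connected. In this appendix, constants depend only on $d,L,\beta,C_0$.

Given $\Lambda\subseteq V$, let $\tau(S)$ be the smallest size of a connected set containing $S\cup\Lambda\cup\{o\}$. The following lemma turns the quadratic inequality A4 into an exponential tail bound.

**Lemma 3.** *There are constants $C,c>0$ such that every function $F$ of $X_\Lambda$ satisfies*
$$\sum_{R:\,\tau(R)>K}\widehat F(R)^2\le e^{C\tau(\emptyset)-cK}\|F\|^2.$$

*Proof.* We move backward through the network in blocks of $b$ layers and control a generating function. Put $\alpha=\beta/2$ and $t'=t-b$.

*Step 1: one block.* Let $\mathcal A=\mathcal L_{t'}\cup V_{t'+1}\cup\dots\cup V_t$ and $\kappa=e^{-\alpha b/L}$. For $v\in\mathcal A$, define
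$$(O_v,a_v)=\begin{cases}(Q_v^{t'},1),&v\in\mathcal L_{t'},\\ (N_v,\kappa),&\text{otherwise.}\end{cases}$$
Let $\omega$ be a positive weight that changes by a factor at most $e^\alpha$ between neighbors. Apply Lemma 2(iii), and then A4 with the weights $\omega_ue^{-\alpha|t(u)-t'|/L}$. For every $G$ this gives
$$\sum_{v\in\mathcal A}a_v\omega_v\|O_vG\|^2\le\sum_{u\in V_{\le t}}\chi_u\omega_u\|Q_u^tG\|^2,\qquad \chi_u=C_1e^{-\alpha|t(u)-t'|/L},\tag{1}$$
where $C_1$ does not depend on $b$. Fix $b\ge L$ so large that $\chi_u\le1/2$ on $\mathcal L_t$. Call two nodes *far* if their distance exceeds $\rho=2b+4$.

*Step 2: a recurrence.* Write $N_E=\prod_{v\in E}N_v$ and $Q_S^t=\prod_{u\in S}Q_u^t$. For a constant $z\in(0,1)$ chosen below, let
$$\Psi_t=\sum_{E\subseteq V_{>t}}\ \sum_{\substack{S\subseteq\mathcal L_t\\ \text{pairwise far}}}(\kappa z)^{|E|}z^{|S|}e^{\alpha\tau(E\cup S)}\|N_EQ_S^tF\|^2.$$
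Fix $E\subseteq V_{>t}$. Call a sequence $(v_1,\dots,v_j;u_1,\dots,u_l)$ *admissible* if:

- the $v_i$ are distinct elements of $\mathcal A$, and those in $\mathcal L_{t'}$ are pairwise far;
- each $u_i$ lies in $\mathcal L_t$ and is far from all other entries.

By Lemma 2, the operators $O_{v_i}$, $Q_{u_i}^t$ and $N_E$ then commute. With $D$ denoting the set of entries, define
$$c_{j,l}=\sum_{\text{admissible}}\Big(\prod_ia_{v_i}\Big)e^{\alpha\tau(E\cup D)}\Big\|\prod_iO_{v_i}\prod_iQ_{u_i}^t\,N_EF\Big\|^2.$$
Then
$$\Psi_{t'}=\sum_E(\kappa z)^{|E|}\sum_j\frac{z^jc_{j,0}}{j!},\qquad \Psi_t=\sum_E(\kappa z)^{|E|}\sum_l\frac{z^lc_{0,l}}{l!}.$$

For $j\ge1$, fix all entries except $v_j$. Let $D$ now be the set of fixed entries, and let $G$ be the product of their operators applied to $N_EF$. Extend the sum over $v_j$ to all of $\mathcal A$, and apply (1) with $\omega_v=e^{\alpha\tau(E\cup D\cup\{v\})}$. There are three kinds of nodes $u$ on the right side.

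- If $u$ is within distance $\rho$ of $D$, its term is at most $C_1e^{\alpha\rho}e^{\alpha\tau(E\cup D)}\|G\|^2$. There are at most $(j+l-1)d^{\rho+1}$ such nodes.
- If $u$ is far from $D$ and lies in $\mathcal L_t$, appending it gives an admissible sequence for $c_{j-1,l+1}$. Also $\chi_u\le1/2$.
- If $u$ is far from $D$ and lies outside $\mathcal L_t$, then $Q_u^t=Q_u^T$, and this operator commutes with all those defining $G$. The term vanishes unless $u\in\Lambda$. In that case it is at most $\chi_ue^{\alpha\tau(E\cup D)}\|G\|^2$.

With $\lambda=\sum_{u\in\Lambda\cap V_{\le t}}\chi_u$ and a constant $C_2\ge1$, we obtain
$$c_{j,l}\le\tfrac12c_{j-1,l+1}+C_2(j+l-1+\lambda)\,c_{j-1,l}.$$
Only the second term lowers $j+l$. Iterating therefore gives
$$c_{j,0}\le\sum_{l\le j}\binom jl2^{-l}C_2^{j-l}\,c_{0,l}\prod_{i=l}^{j-1}(i+\lambda).$$
Take $z=1/(2C_2)$. By the negative binomial series,
$$\sum_j\frac{z^jc_{j,0}}{j!}\le\sum_l\frac{(z/2)^lc_{0,l}}{l!}(1-C_2z)^{-(l+\lambda)}=2^\lambda\sum_l\frac{z^lc_{0,l}}{l!}.$$
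Thus $\Psi_{t'}\le2^\lambda\Psi_t$.

*Step 3: the tail.* Apply Step 2 at $t=T,T-b,\dots$ until $t'\le0$. The values of $\lambda$ sum to $O(|\Lambda|)$, by the geometric decay in (1). Only sets $S\subseteq\Lambda$ contribute to $\Psi_T$, so $\Psi_T\le2^{|\Lambda|}e^{\alpha\tau(\emptyset)}\|F\|^2$. Since $|\Lambda|\le\tau(\emptyset)$, we conclude that
$$\sum_R\widehat F(R)^2\sum_{E\subseteq R}(\kappa z)^{|E|}e^{\alpha\tau(E)}\le e^{C_3\tau(\emptyset)}\|F\|^2.\tag{2}$$

Choose an integer $\ell$ with $\kappa ze^{\alpha\ell/2}\ge1$. Given $R$, let $E\subseteq R$ be maximal subject to having pairwise distances greater than $2\ell$. If $|E|\ge2$, a connected set containing $E$ has at least $\ell$ nodes in each of the disjoint radius-$\ell$ balls around its points. Hence $\tau(E)\ge\ell(|E|-1)$, and the inner sum in (2) is at least $\kappa ze^{\alpha\tau(E)/2}$.

By maximality, $\tau(R)\le\tau(E)+|E|d^{2\ell+1}\le(1+d^{2\ell+1})\tau(E)$. The inner sum is therefore at least $\kappa ze^{c\tau(R)}$ for a constant $c>0$. The lemma follows from (2) and $\tau(\emptyset)\ge1$. $\square$

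*Proof of Theorem 2.* The recursion has depth at most $T$, so it makes at most $(2d+1)^T$ moves. At every move, $\Lambda\cup\{o\}$ lies in the set formed by the nodes on the call stack and their parents. This set is connected, so $\tau(\emptyset)\le(d+1)T$.

Consider the exact state, which consists of the coefficient vectors of all the indicators $1\{X_\Lambda=a\}$. Their squared norms sum to one. If $R\notin\mathcal S_K$, then $\tau(R)>K$. By Lemma 3, the part of the exact state outside $\mathcal S_K$ has norm at most $e^{\{C(d+1)T-cK\}/2}$.

An insertion is an isometry, a deletion is its adjoint, and truncation is an orthogonal projection. Each move and truncation therefore increases the distance from the exact state by at most that amount. It follows that
$$|\widehat p_K-\mathsf P(X_o=1)|\le(2d+1)^Te^{\{C(d+1)T-cK\}/2},$$
which is at most $\varepsilon$ for the stated $K$.

Every member of $\mathcal S_K$ is a subset of the nodes of a walk from $o$ of length at most $2K$. Thus $\mathcal S_K$ can be listed in time $e^{O(K)}$. At most $2^{(d+1)T}$ vectors are stored, which gives the running time. $\square$

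## Appendix C. The effect of removing one layer

Write $\partial_uG=(G|_{X_u=1}-G|_{X_u=-1})/2$, and let $\partial_u^t$ be the operator that applies $\partial_u$ to each $F_R^t$. If $\sigma_u^t$ is the conditional standard deviation of $X_u$ given the other nodes of $V_{\le t}$, then
$$\|Q_u^tF\|^2=E\left[(\sigma_u^t)^2|\partial_uF^t|^2\right].\tag{3}$$
Define $D_wF=X_wN_wF$, so that $\|D_wF\|=\|N_wF\|$.

Let $A_{uw}$ and $e_{uw}$ be numbers, both zero unless $u$ is a parent of $w$, such that $|\partial_u\theta_w-A_{uw}|\le e_{uw}$ everywhere. Put $\zeta_{uw}=A_{uw}^2+e_{uw}$. From here on, $C$ denotes an absolute constant.

**Lemma 4.** *Let $u\in V_{\le t-1}$, and let all sums run over $w\in V_t$.*

*(a) If $\zeta=\sum\zeta_{uw}\le1$, then*
$$\|Q_u^{t-1}F\|\le(1+C\zeta)\Big(\|Q_u^tF\|+\Big\|\sum A_{uw}D_wF\Big\|\Big)+C\sum\zeta_{uw}\|N_wF\|.$$

*(b) If all $e_{uw}$ vanish and $\ell=\sum|A_{uw}|\le1$, then*
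$$\Big\|\partial_u^{t-1}F-\partial_u^tF-\sum A_{uw}D_wF\Big\|\le C\ell\Big(\|\partial_u^tF\|+\sum|A_{uw}|\,\|N_wF\|\Big).$$

*Proof.* Condition on the nodes of $V_{\le t-1}$ other than $u$. Then $\theta_w=\theta_w^0+k_wX_u$, where $|k_w-A_{uw}|\le e_{uw}$ and $k_w^2\le2\zeta_{uw}$.

For $r\in[-1,1]$, let $P_r$ be the product law on layer $t$ with means $m_w(r)=\tanh(\theta_w^0+rk_w)$. Let $\mathcal T_r$ send a vector-valued function of layer $t$ to its coefficients in the corresponding innovation basis. It is an isometry from $L_2(P_r)$, whose norm we denote by $\|\cdot\|_r$. Let $G=F^t$, and let $G^r$ be its affine extension to $X_u=r$. Then $F^{t-1}=\mathcal T_xG^x$ when $X_u=x$.

For a single bit with mean $m=\tanh\theta$, the coefficients of a function $g$ are $(Eg,\,s\,\partial g)$. Their derivative in $\theta$ is $(s^2\partial g,\,-ms\,\partial g)$, which is the coefficient vector of $(1-mX)\partial g$. Hence, for any fixed function $g$ of layer $t$,
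$$\frac{d}{dr}\mathcal T_rg=\mathcal T_r\sum k_wD_w^rg,\qquad D_w^r=\{1-m_w(r)X_w\}\partial_w.\tag{4}$$
At $r=X_u$, the operator $D_w^r$ represents $D_w$. It is a contraction of $L_2(P_r)$. The logarithm of $1-m_w(r)X_w$ is $2|k_w|$-Lipschitz in $r$, so pointwise
$$|D_w^rg-D_w^{r'}g|\le C|k_w|\,|D_w^{r'}g|.\tag{5}$$

*Part (b).* By (4),
$$\partial_uF^{t-1}=\tfrac12\int_{-1}^1\mathcal T_rY_r\,dr,\qquad Y_r=\partial_uG+\sum k_wD_w^rG^r.$$
When $X_u=x$, the function $\partial_u^tF+\sum A_{uw}D_wF$ is represented by $\mathcal T_xY_x$. Put $\Omega=\|\partial_uG\|_x+\sum|k_w|\,\|D_w^xG^x\|_x$.

Using (5) and $G^r-G^x=(r-x)\partial_uG$, we get $\|Y_r-Y_x\|_x\le C\ell\Omega$ and $\|Y_r\|_x\le C\Omega$. Equation (4) and Gronwall's inequality give $|\mathcal T_rg-\mathcal T_xg|\le C\ell\|g\|_x$ for every $g$. Thus $|\mathcal T_rY_r-\mathcal T_xY_x|\le C\ell\Omega$. Integrate in $r$, and apply Minkowski's inequality over the earlier layers.

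*Part (a).* Let $\bar F=(I-Q_u^t)F$ and $\bar G=\bar F^t$. Then $\bar G$ does not depend on $X_u$, and
$$\|Q_u^{t-1}F\|\le\|Q_u^tF\|+\|Q_u^{t-1}\bar F\|.\tag{6}$$
By (5), for all $r$,
$$\Big|\sum k_wD_w^r\bar G\Big|\le\Phi:=\Big|\sum A_{uw}D_w^0\bar G\Big|+C\sum\zeta_{uw}|D_w^0\bar G|.$$
Equation (4) and the Cauchy–Schwarz inequality give $|\partial_u\bar F^{t-1}|^2\le\frac12\int_{-1}^1\|\Phi\|_r^2\,dr$.

Let $\hat m$ be the mean of $X_u$ under our conditioning. We claim that, pointwise,
$$(1-\hat m^2)\,\tfrac12\int_{-1}^1P_r\,dr\le e^{\zeta}\Big(\frac{1+\hat m}2P_1+\frac{1-\hat m}2P_{-1}\Big).\tag{7}$$
The second derivative of $\log P_r$ in $r$ lies in $[-2\zeta,0]$. Hence $P_r\le e^\zeta P_1^{(1+r)/2}P_{-1}^{(1-r)/2}$. Writing $P_1/P_{-1}=e^{2a}$, we see that (7) follows from
$$1-\hat m^2\le a\coth a+\hat ma.$$
By symmetry and continuity, take $a>0$. If $a\ge2$, the right side is at least $a(1+\hat m)\ge1-\hat m^2$. If $a\le2$, Lambert's continued fraction gives
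$$a\coth a\ge1+\frac{a^2}{3+a^2/5}\ge1+\frac{a^2}4,$$
while $\hat m^2+\hat ma\ge-a^2/4$. This proves (7). The mixture in (7) is the actual conditional law of layer $t$, so (3) yields
$$\|Q_u^{t-1}\bar F\|\le e^{\zeta/2}\|\Phi\|.\tag{8}$$

It remains to bound $\Phi$ in terms of $F$. Write $X$ for the values in layer $t$, and $X^w$ for $X$ with coordinate $w$ flipped. The mean of $X_u$ given all other nodes of $V_{\le t}$ has the form $\tilde m(X)=\tanh(\mathrm{const}+\sum k_wX_w)$, and $\bar G=G^{\tilde m}$. Write $E_u$ for this conditional expectation. Direct subtraction gives
$$D_w^0\bar G=E_u[D_w^0G]+\mathrm{Rem}_w,$$
where
$$\mathrm{Rem}_w=\tfrac12X_w\{1-m_w(0)X_w\}\{\tilde m(X)-\tilde m(X^w)\}\,\partial_uG(X^w).$$

We have $|\tilde m(X)-\tilde m(X^w)|\le C|k_w|\{1-\tilde m(X^w)^2\}$. Also, $1-m_w(0)X_w$ is at most $C$ times the probability of the flipped value of $X_w$ given its parents. Changing variables from $X$ to $X^w$ and using (3), we obtain
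$$\|\mathrm{Rem}_w\|\le C\zeta_{uw}^{1/2}\|Q_u^tF\|.$$
Finally, $E_u$ is a contraction, $|A_{uw}|\le\zeta_{uw}^{1/2}$, and (5) compares $D_w^0$ with $D_w$. Therefore
$$\|\Phi\|\le\Big\|\sum A_{uw}D_wF\Big\|+C\sum\zeta_{uw}\|N_wF\|+C\zeta\|Q_u^tF\|.$$
Combining this with (6) and (8) proves (a). $\square$

## Appendix D. Proofs of Theorem 1 and Corollary 1

We first prove the two statements of Section 4.

*Proof of Lemma 1.* Call a matrix *sparse* if its entries, and its numbers of nonzero entries per row and column, are bounded in terms of $\Delta,\delta,\eta$. A *sparse square* is a matrix $YY^\top$ with $Y$ sparse. Sparse squares are closed under addition and under congruence by sparse matrices.

Every sparse, symmetric, diagonally dominant matrix with nonnegative diagonal is a sparse square. Indeed, it is a nonnegative diagonal matrix plus a nonnegative combination of the matrices $(\mathbf e_u\pm\mathbf e_v)(\mathbf e_u\pm\mathbf e_v)^\top$.

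Let $\mathcal E$ delete all entries between different colors. This map contracts the operator norm and preserves sparse squares. Let $\Sigma$ be the diagonal of $J$, and put $\tilde J=\Sigma^{-1/2}J\Sigma^{-1/2}$. Then $\mathcal E(\tilde J)=I$, and the spectrum of $\tilde J$ lies in $[0,1/\delta']$.

For small $\eta_1\le1/2$, choose a polynomial $p$ with $|p(t)^2-t|\le\eta_1$ on that interval. Then $D=\mathcal E(p(\tilde J)^2)$ is a sparse square with $\|D-I\|\le\eta_1$. Let $\lambda\ge2$ be a constant bounding its absolute row sums. Then $\lambda I-D$ is also a sparse square.

Let $q$ be a partial sum of the series
$$t^{-1/2}=\lambda^{-1/2}\sum_{j\ge0}\binom{2j}j4^{-j}(1-t/\lambda)^j,$$
accurate to $\eta_1$ on $[1/2,3/2]$. The polynomial $1-tq(t)^2$ has odd degree and is nonnegative on $[0,\lambda]$. By the Markov–Lukács theorem (Szegő, 1975, Theorem 1.21.1), any such polynomial equals $tf_1(t)^2+(\lambda-t)f_2(t)^2$ for real polynomials $f_1,f_2$. Therefore
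$$\Xi=q(D)\,p(\tilde J)^2\,q(D)+\{I-Dq(D)^2\}$$
is a sparse square.

Since $D$ is block diagonal, $\mathcal E(\Xi)=I$. Since $\|q(D)-I\|=O(\eta_1)$, we have $\|\Xi-\tilde J\|=O(\eta_1/\delta')$. Take $BB^\top=\Sigma^{1/2}\Xi\Sigma^{1/2}$ with $\eta_1$ small enough. The polynomials depend only on $\Delta,\delta,\eta$, so all factors are computable in polynomial time. $\square$

*Proof of Proposition 1.* Fix $t$ and $F$, and consider only nodes of $V_{\le t}$. Put $n_u=\|N_uF\|$ and $q_u=\|Q_u^tF\|$. Write $|n|$ and $|q|$ for the Euclidean norms of these vectors. Write $|n|_x,|n|_y,|n|_z$ for the norms over nodes of each type. We first treat constant weights. Below, $o(1)$ refers to $H\to\infty$ with $\eta,M$ fixed, uniformly in the instance, $t$ and $F$.

On edges with no $z$ endpoint, let $A_{uw}$ be the coupling in $\pi$, and let $e_{uw}=0$. On the other edges, let $A_{uw}=0$ and $e_{uw}=\sup|\partial_u\theta_w|=o(1)$. The number of the latter edges at a node is bounded independently of $H$, so $\|(e_{uw})\|=o(1)$. We repeatedly use the fact that, for any matrix $Y$,
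$$\sum_u\Big\|\sum_wY_{uw}D_wF\Big\|^2\le\|Y\|^2\sum_wn_w^2.\tag{9}$$

*Nodes of types $x$ and $z$.* An $x$ node lives for at most one round. Its total $\zeta_u=\sum_w\zeta_{uw}$ is therefore at most $\eta^2+1/M+o(1)$. For a $z$ node, $\zeta_u=o(1)$. Iterating Lemma 4(a) gives, for both types,
$$n_u\le e^{C\zeta_u}\Big(q_u+\sum_s\Big\|\sum_{w\in V_s}A_{uw}D_wF\Big\|+C\sum_w\zeta_{uw}n_w\Big).$$

An $x$ node has children of a given color in at most one layer. For each color, the corresponding part of $A$ is thus a direct sum of submatrices of $J'$, and has norm at most $\eta$. Its $y$ children also lie in one layer. That part of $A$ is a direct sum of copies of $[B,\dots,B]/\sqrt{MH}$, with $B$ repeated $H$ times, and has norm at most $\|B\|/\sqrt M$.

The $x$-to-$x$ part of $(\zeta_{uw})$ has row and column sums at most $\eta^2$. Its $x$-to-$y$ part has row sums at most $1$ and column sums $O(1/H)$, so its norm is $o(1)$. By (9),
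$$|n|_x\le e^{C(\eta^2+1/M)+o(1)}\Big\{|q|+\frac{\|B\|}{\sqrt M}|n|_y+(k\eta+C\eta^2)|n|_x+o(1)|n|\Big\},\tag{10}$$
$$|n|_z\le2|q|+o(1)|n|.\tag{11}$$

*Nodes of type $y$.* For such a node, $\sum_w|A_{uw}|=o(1)$. Conditioning on its children therefore changes its log odds by $o(1)$. Its own field $\theta_u$ is $o(1)$, unless it is in the first layer, where the field is a constant. Hence there is a constant $\sigma_u\le1$ with $\sigma_u^s=\{1+o(1)\}\sigma_u$ for all $s$.

Lemma 4(b) first shows, by backward induction, that every $\|\partial_u^sF\|$ is at most $2(\|\partial_u^tF\|+\sum_w|A_{uw}|n_w)$. Now sum its vector differences over the layers, multiply by $\sigma_u$, and use (3). This gives
$$n_u\le2q_u+\Big\|\sum_wA_{uw}D_wF\Big\|+o(1)\sum_w|A_{uw}|n_w.$$

Divide the $y$-to-$x$ part of $A$ into blocks indexed by a batch of $y$ nodes and a round of $x$ nodes. Each block has norm at most $\|B\|/\sqrt M$. Each batch meets at most $M$ rounds, and each round meets at most $M$ batches. This part of $A$ therefore has norm at most $\sqrt M\|B\|$. The same argument bounds the norm of its entrywise absolute value independently of $H$. Thus
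$$|n|_y\le2|q|+\{\sqrt M\|B\|+o(1)\}|n|_x.\tag{12}$$

*Choice of constants.* Substitute (11) and (12) into (10), and use $\|B\|^2\le1-\delta'+\eta$. The coefficient of $|n|_x$ on the right is at most
$$e^{C(\eta^2+1/M)}\{1-\delta'+(k+1)\eta+C\eta^2\}+o(1).$$
Choose $\eta$ small and $M$ large so that the first term is below one. Then choose $H$ large so that the whole expression is below one. This gives $|n|=O(|q|)$.

For general weights, repeat the argument with $\omega_u^{1/2}n_u$ and $\omega_u^{1/2}q_u$. Each matrix entry is multiplied by $(\omega_u/\omega_w)^{1/2}=1+O(\beta)$, because $u,w$ are neighbors. The degree is now fixed, so each operator norm changes by $O(\beta)$. For small enough $\beta$ the coefficient stays below one, which proves A4. $\square$

The last lemma shows that A4 also controls the bias due to the starting state.

**Lemma 5.** *Suppose A3 and A4 hold with the same constants for all choices of means in the first layer. Let $f(x)=E[X_o\mid X_{V_1}=x]$. Then*
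$$\max f-\min f\le2|V_1|\sqrt{C_0}\,e^{-\beta(T-1)/(2L)}.$$

*Proof.* Apply A4 with $t=T$, $F=X_o$ and $\omega_u=e^{\beta\{T-t(u)\}/L}$. Only $u=o$ contributes to the right side, which is at most $C_0$.

Take $u\in V_1$ and give it mean zero. Since $F_\emptyset^1=f$, equation (3) gives
$$E(\partial_uf)^2\le\|N_uF\|^2\le C_0e^{-\beta(T-1)/L}.$$
The function $f$ does not depend on the first-layer means. Letting the other means tend to $\pm1$ makes this bound pointwise. Now change one coordinate at a time. $\square$

*Proof of Theorem 1.* Fix a spin $v$ and an accuracy $\varepsilon'$. End the network of Section 4 at a layer that updates $x_v$, and let $o$ be that node. The updates preserve $\pi$, so the mean of $f$ under $\pi$ is $E_\mu[x_v]$.

We have $|V_1|=O(n)$. By Proposition 1 and Lemma 5, some depth $T=O(\log(n/\varepsilon'))$ gives
$$|\mathsf P(X_o=1)-\mu(x_v=1)|\le\varepsilon'/2.$$
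Theorem 2 then estimates $\mu(x_v=1)$ to within $\varepsilon'$ in time $(n/\varepsilon')^{O(1)}$.

Fixing spins replaces $J$ by a principal submatrix and changes $h$. This preserves A1, and it preserves A2 by eigenvalue interlacing. For $i=1,\dots,n$, estimate the law of $x_i$ given $x_1^*,\dots,x_{i-1}^*$ to accuracy $\varepsilon'=\varepsilon/(8n)$. Let $x_i^*$ be a value whose estimated probability $\widehat p_i$ is at least $1/2$. With $J$ the input matrix, return
$$\widehat Z=\frac{\exp\left(\tfrac12x^{*\top}Jx^*+h^\top x^*\right)}{\prod_i\widehat p_i}.$$
The true conditional probabilities $p_i$ multiply to $\mu(x^*)$. Hence $\widehat Z/Z=\prod_ip_i/\widehat p_i$. Each factor is within $\varepsilon/(4n)$ of one, so the product lies in $[1-\varepsilon,1+\varepsilon]$. $\square$

*Proof of Corollary 1.* Every node has all its children in one layer. In the notation of the proof of Proposition 1, Lemma 4(a) and (9) give
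$$|n|\le(1+Cc\delta)\{|q|+(1-\delta)|n|\}+Cc\delta|n|.$$
For a small absolute $c$, the coefficient of $|n|$ on the right is at most $1-\delta/2$. Weights are introduced as before, so A4 holds for all first-layer means.

The same argument applies to the network formed by any final segment of the layers. Keep only the last $O(\log(|V|/\varepsilon))$ layers. If any layers were removed, make the first retained layer uniform. By Lemma 5 this changes the estimand by at most $\varepsilon/2$. Theorem 2 completes the proof. $\square$
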